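\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\BH}{\mathbb{H}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\tab}{\rightsquigarrow}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Geo}{Geo}
\DeclareMathOperator{\Anc}{Anc}
\def\inv{^{-1}}

\begin{document}

\title[Rational subsets and hanging surfaces]{On the rational subset problem
for graphs of groups with hanging surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use plane hyperbolic geometry to show that decidability of the rational
subset problem passes from the vertex groups to the fundamental group of any
finite graph of groups in which every edge with infinite edge group meets a
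hanging Fuchsian vertex. This extends the theorem of Kambites, Silva and
Steinberg on finite edge groups, with no extra assumption on the remaining
vertex groups. In particular, the rational subset and submonoid membership
problems are decidable for surface groups, which answers an open question, and
for all finitely generated elementarily free groups. We show further that the
geodesic words representing a rational subset of a closed hyperbolic surface
group form an effectively computable regular language. Consequently these
subsets form an effective Boolean algebra.
\end{abstract}
\maketitle

\section{Introduction}

Membership problems are among the oldest algorithmic questions about infinite
groups. One is given an element of a finitely generated group $G$ and a finite
description of a subset, and must decide whether the element lies in the
subset. When the subset is described by a finite automaton, this is the
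\textit{rational subset problem} for $G$. It contains as special cases the word
problem and the membership problems for finitely generated subgroups and
submonoids; see \cite{Lohrey24} for a survey.

The problem is decidable for free groups \cite{Benois69} and for abelian groups,
and decidability passes to finite extensions \cite{Grunschlag99}. Kambites,
Silva and Steinberg \cite{KSS} proved that it also passes from the vertex groups
to the fundamental group of a finite graph of groups with \textit{finite} edge
groups; see also Lohrey and S\'enizergues \cite{LohreySenizergues}. For subgroup
membership there are combination theorems which allow infinite edge groups
\cite{KWM}. For rational subsets, cyclic edge groups already cause trouble:
Lohrey and Steinberg \cite{LohreySteinberg} showed that the problem is
undecidable in the graph group on a three-edge line, which is built from three
copies of $\BZ^2$ by cyclic amalgamation. The positive results which we know for
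infinite edge groups concern either special groups, such as the solvable
Baumslag--Solitar groups \cite{CCZ} and the graph groups on transitive forests
\cite{LohreySteinberg}, or special submonoids \cite{DolinkaGray}.

A basic test case is the fundamental group of a closed hyperbolic surface. Here
even the submonoid membership problem has remained open; see
\cite[Section~3.1]{FGN} and the introduction to \cite{FoniqiGray}. Margolis,
Meakin and \v{S}uni\'k \cite{MMS} decided membership in the prefix monoid of an
orientable surface group. Foniqi and Gray \cite{FoniqiGray} treated Magnus
submonoids, certain graded submonoids, and submonoids whose generators have
non-negative exponent sum in a suitable letter. Most recently,
Asencio-Mart\'in, Britnell, Duncan, Francoeur and Rees \cite{ABDFR} gave a
folding procedure which eventually finds the geodesic representatives of a
rational subset, provided that the subset satisfies a convexity hypothesis; they
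can detect completion when the subset is a submonoid. The difficulty in general
is that the paths of an automaton cannot be reversed, so the usual proofs that
finitely generated subgroups are quasiconvex do not apply.

The purpose of this paper is to extend the theorem of \cite{KSS} to a class of
splittings with infinite edge groups which includes this case. We allow any edge
that meets a \textit{hanging Fuchsian} vertex, of the kind found in JSJ theory
\cite{Bowditch98,RipsSela}. The basic example of such a vertex is a compact
surface of negative Euler characteristic, attached along its boundary
components. Our main result, Theorem~\ref{thm_main}, says that the fundamental
group of such a graph of groups has decidable rational subset problem exactly
when all the vertex groups do. The other vertex groups need not be hyperbolic or
finitely presented, and the edge groups need not be malnormal or undistorted in
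them.

After some preliminaries in Section~\ref{sec_prelim}, we prove in
Section~\ref{sec_bottleneck} the geometric fact on which everything rests.
Roughly, if an automaton moving in the hyperbolic plane can get from one point
to another, then it can do so by way of a bounded neighbourhood of any
prescribed point between them. Away from the cusps, this remains true if the
automaton may make an arbitrary infinite set of parabolic jumps. We borrow from
Jacques and Short \cite{JacquesShort} the idea that a semigroup of plane
isometries with a large limit set has to be a group. The main new step is to
show that paths which go around large discs force the limit set to be the whole
circle.

Section~\ref{sec_local} contains a local-to-global principle for trees, which
turns this geometry into a finite certificate of non-membership. In
Section~\ref{sec_gog} we prove the main theorem. We deduce that the rational
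subset problem is decidable for surface groups, for finitely generated Fuchsian
groups, and for every finitely generated group with the first-order theory of a
non-abelian free group.

In Section~\ref{sec_benois} we show that Benois' description of the rational
subsets of a free group carries over to closed hyperbolic surface groups. The
geodesic representatives of \textit{every} rational subset form a regular
language, and an automaton for it can be computed. For these groups, therefore,
the goal of \cite{ABDFR} can be reached without a convexity hypothesis. Finally,
Section~\ref{sec_questions} shows that the conditions on a hanging vertex cannot
simply be dropped, and records some questions.

\section{Preliminaries}\label{sec_prelim}

In this section we fix notation and collect the known results which we use.

\subsection{Automata and Configurations}

In a directed graph we write $x\le y$, and call $x$ an \textit{ancestor} of $y$,
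if there is a (possibly empty) directed path from $x$ to $y$. If there is an edge
from $x$ to $y$ then $y$ is a \textit{successor} of $x$.

A \textit{finite automaton} over a group $G$ is a finite directed graph, with
vertex set $Q$ say, whose edges are labelled by elements of $G$. The labels of
the paths from a chosen initial state to a chosen set of terminal states form a
\textit{rational subset}. The \textit{configuration graph} has vertex set
$G\times Q$, and an edge from $(g,p)$ to $(ga,q)$ for each $g\in G$ and each edge
from $p$ to $q$ labelled $a$. The group $G$ acts freely on it from the left.
Since $g\in X$ if and only if $1\in Xg\inv$, the rational subset problem is
equivalent to deciding, given an automaton and states $p$ and $q$, whether
$(1,p)\le(1,q)$. Its decidability does not depend on the finite generating set,
and is inherited by finitely generated subgroups. As in \cite{KSS}, the group is
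always fixed and is not part of the input.

\subsection{Lattices in the Hyperbolic Plane}\label{sub_lattices}

We write $\BH$ for the hyperbolic plane and $\partial\BH$ for its boundary
circle. The word \textit{Euclidean} refers to a fixed identification of
$\BH\cup\partial\BH$ with the closed unit disc. A \textit{line} is a
bi-infinite geodesic. In the upper half-plane model, the distance $d$ from a
point $w$ to the vertical line over $a\in\mathbb{R}$ satisfies
\begin{equation}\label{eq_sinh}
\sinh d=|\re w-a|/\im w.
\end{equation}

By a \textit{lattice} we mean a group $\Gamma$ with a proper isometric action on
$\BH$ whose quotient has finite area. The action may have a finite kernel and
may reverse orientation. A \textit{cusp} is a fixed point of a parabolic element,
and an \textit{axis} is the axis of a hyperbolic element. We need the following
standard facts; see \cite{Beardon} for background.
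\begin{itemize}
\item[(H1)] There are finitely many orbits of cusps, and none if $\Gamma$ is
cocompact. There is an invariant, locally finite family of disjoint horoballs,
one centred at each cusp.
\item[(H2)] Every orbit in $\partial\BH$ is dense. Distinct axes have no common
endpoint, and only finitely many translates of a given axis meet a given compact
set.
\item[(H3)] For some compact $C\subseteq\BH$, the set $\Gamma C$ contains
infinitely many orbits of axes.
\item[(H4)] If two geodesic rays start at distance at most $1$ from one another
and have different endpoints, then the line joining these endpoints lies in the
$3$-neighbourhood of their union.
\end{itemize}
For (H3), take a Schottky subgroup of rank two and a compact set $C$ whose
translates under this subgroup cover the convex hull of its limit set.
Infinitely many of its axes meet $C$, and by (H2) they fall into infinitely many
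$\Gamma$-orbits. Statement (H4) holds because triangles in $\BH$, including
ideal ones, are $1$-slim.

Suppose that $\Gamma$ has cusps. Then $\BH$ has a locally finite
$\Gamma$-invariant tessellation by finitely many orbits of finite-sided ideal
polygons, whose vertices are the cusps \cite{EpsteinPenner}. (The construction
depends only on the family of horoballs, so torsion and reflections do no harm.)
We call the dual graph $T$ the \textit{tree of $\Gamma$}. It is a locally finite
tree, on which $\Gamma$ acts with finite stabilisers and finitely many orbits.
The edges dual to the sides ending at a cusp $\xi$ form a bi-infinite path
$\ell_\xi$, called a \textit{cusp line}, on which the stabiliser of $\xi$ acts
with finitely many orbits. Each vertex of $T$ lies on a finite, non-zero number
of cusp lines, and two cusp lines share at most one edge.

\subsection{Graphs of Groups and Hanging Vertices}

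We refer to \cite{Serre} for graphs of groups and their Bass--Serre trees. Call
a vertex $v$ of a graph of groups \textit{hanging} if its group $G_v$ can be made
a lattice in such a way that
\begin{itemize}
\item[(i)] for each edge at $v$ whose group is infinite, the image of that group
in $G_v$ is the full stabiliser of a cusp; and
\item[(ii)] the cusps belonging to different edges lie in different
$G_v$-orbits, the two ends of a loop being counted as different edges.
\end{itemize}
For example, $G_v$ may be the fundamental group of a compact surface or
$2$-orbifold of negative Euler characteristic, with the infinite edge groups
carried by distinct boundary components. The surface need not be orientable, and
may be a pair of pants.

We shall dispose of finite edge groups by the following result.

\begin{theorem}[{\cite[Theorem~5.1]{KSS}}]\label{thm_kss}
Suppose that a finite connected graph of groups has finite edge groups, and
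finitely generated vertex groups with decidable rational subset problem. Then
its fundamental group has decidable rational subset problem.
\end{theorem}

\section{Bottlenecks in the Hyperbolic Plane}\label{sec_bottleneck}

In this section we study directed graphs in $\BH$ which are invariant under a
lattice. The outcome, Theorem~\ref{thm_bottleneck}, will be applied to lattices
with cusps in Section~\ref{sec_local} and to cocompact lattices in
Section~\ref{sec_benois}.

Fix a lattice $\Gamma$ and horoballs as in (H1). A \textit{$\Gamma$-graph} is a
non-empty directed graph $Z$ on which $\Gamma$ acts with finitely many orbits of
vertices, together with an equivariant map from its vertices to $\BH$, such that
the following holds for some constant $D$: the two ends of each edge are either
within $D$ of each other, or both within $D$ of the same horoball. There may be
infinitely many orbits of edges. We speak of vertices as if they were points of
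$\BH$, although the map need not be injective. A bounded set contains only
finitely many vertices.

By passing to a subgroup of index at most two, we assume throughout this section
that $\Gamma$ preserves orientation. By shrinking the horoballs and increasing
$D$, we assume that no vertex lies in a horoball. Call a line
\textit{$L$-thick} if each of its points is at distance at most $L$ from a
vertex. Such a line enters no horoball to depth greater than $L$, and so does
not end at a cusp. A limit of $L$-thick lines is $L$-thick. Put $D_L=D+L+1$.

\begin{lemma}\label{lem_edges}
Let $Z$ be a $\Gamma$-graph.
\begin{itemize}
\item[(i)] For each $\varepsilon>0$ there is a finite set $F$ of vertices such
that any edge with neither end in $F$ has its ends at Euclidean distance less
than $\varepsilon$.
\item[(ii)] If the ends of an edge are not strictly on the same side of an
$L$-thick line, then one of them is within $D_L$ of that line.
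\item[(iii)] For all $L,r>0$ there is $r'$ with the following property. Let $U$
be an open half-plane bounded by an $L$-thick line $\delta$, and let $u$ be a
vertex with $d(u,\delta)\le r$. If $u$ has a successor $v\in U$ with
$d(v,\delta)>r$, then it has such a successor with $d(u,v)\le r'$.
\end{itemize}
\end{lemma}
\begin{proof}
If (i) fails, there are edges whose ends $x_n$ and $y_n$ converge to distinct
points of $\partial\BH$. For large $n$, both ends lie in the $D$-neighbourhood of
some horoball $B_n$ of the family. This neighbourhood is convex, and the segments
$[x_n,y_n]$ all meet some compact set, so only finitely many horoballs occur. But
the $D$-neighbourhood of a horoball accumulates at only one boundary point, a
contradiction.

Statement (ii) is clear if the ends are within $D$ of each other. Otherwise they
are within $D$ of a horoball. The smaller horoball at depth $L+1$ inside it
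misses the line, and is joined to the two ends by segments of length at most
$D_L$. One of these segments must meet the line.

Suppose that (iii) fails. After translating and passing to a subsequence, we have
a fixed vertex $u$, half-planes $U_n$ bounded by $L$-thick lines $\delta_n$, and
successors $v_n\in U_n$ of $u$ with $d(v_n,\delta_n)>r$, such that no successor
within distance $n$ of $u$ has these two properties. We may assume that $U_n$
converges to a half-plane $U$, bounded by an $L$-thick line $\delta$. Only
finitely many horoballs are within $D$ of $u$, so we may also assume that $v_n$
converges to a cusp. This cusp lies in the closure of $U$ and is not an endpoint
of $\delta$. Hence some $v_m$ satisfies $v_m\in U$ and $d(v_m,\delta)>r$. Then
$v_m\in U_n$ and $d(v_m,\delta_n)>r$ for all large $n$, which is a contradiction.
\end{proof}

A sequence of paths \textit{escapes} if each vertex of $Z$ lies on only finitely
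many of them. By Lemma~\ref{lem_edges}(i), any Hausdorff limit in the closed disc
of the vertex sets of an escaping sequence is a connected subset of
$\partial\BH$. We say that $Z$ \textit{sweeps} if it has an escaping sequence of
paths whose initial and terminal vertices converge to distinct points of
$\partial\BH$.

We first show that sweeping paths can be brought into a standard position with
respect to any axis. Given an oriented line $\gamma$ and a vertex $z$, let
$N(\gamma,z)$ be the closed half-plane which contains an initial ray of $\gamma$
and is bounded by the perpendicular to $\gamma$ through $z$. Call $(\gamma,z)$ a
\textit{$K$-pinch} if $d(z,\gamma)\le K$ and there is a sequence of paths through
$z$ such that
\begin{itemize}
\item[(P1)] each of their vertices outside $N(\gamma,z)$ is at distance greater
than $K$ from $\gamma$; and
\item[(P2)] their initial vertices lie to the left of $\gamma$, their terminal
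vertices lie to the right of $\gamma$, and both converge to the terminal point of
$\gamma$.
\end{itemize}

\begin{lemma}\label{lem_pinch}
If $Z$ sweeps, then $\BH$ can be oriented so that the following holds. For every
$L$-thick axis $\alpha$ and every $K\ge D_L$, there is a $K$-pinch $(\gamma,z)$ in
which $\gamma$ is a translate of $\alpha$.
\end{lemma}
\begin{proof}
Take escaping paths $\pi_n$ whose initial and terminal vertices tend to distinct
points $a$ and $b$. Cut each one off at its first vertex at Euclidean distance at
least $|a-b|/2$ from $a$. By Lemma~\ref{lem_edges}(i), after passing to a
subsequence, the paths accumulate only on a proper closed arc $J$ centred at $a$,
and their terminal vertices tend to an endpoint of $J$. Let $I$ be the subarc of
$J$ from $a$ to this endpoint, and orient $\BH$ so that $I$ runs in the positive
direction.

By (H2), some translate $\gamma$ of $\alpha$ has an endpoint in the interior of
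$I$. Choose oriented upper half-plane coordinates in which this endpoint is $0$,
the line $\gamma$ is the imaginary axis, and $[-2,2]\subseteq I$. Orient $\gamma$
upwards. The Euclidean lengths of the edges of $\pi_n$ tend uniformly to zero, so
there are subpaths $\pi_n'$ which accumulate only on $[-1,1]$, and whose initial
and terminal vertices tend to $-1$ and $1$ respectively.

By Lemma~\ref{lem_edges}(ii), for large $n$ the path $\pi_n'$ has a vertex within
$K$ of $\gamma$. Let $z_n$ be such a vertex of greatest modulus. Then $z_n\to0$
by \eqref{eq_sinh}. Some element of $\Gamma$ acts as $w\mapsto\lambda w$ with
$\lambda>1$. Translate $\pi_n'$ by a power of this element so that
$1\le|z_n|\le\lambda$. The vertices $z_n$ now lie in a bounded set, so along a
subsequence they are all equal to one vertex $z$. The choice of $z_n$ gives (P1).
The dilation factors tend to infinity, which gives (P2).
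\end{proof}

Write $\Anc(z)$ for the set of ancestors of $z$, and $\Lambda(z)$ for the set of
its accumulation points in $\partial\BH$. The next proposition is the heart of
the paper. Its proof plays two nearby pinches at the same vertex against each
other: an outgoing path of one has to enter a region which is almost surrounded
by an incoming path of the other.

\begin{proposition}\label{prop_limit}
If $Z$ sweeps, then $\Lambda(v)=\partial\BH$ for some vertex $v$.
\end{proposition}
\begin{proof}
Orient $\BH$ as in Lemma~\ref{lem_pinch}. By (H3), we can fix $L$ such that there
are infinitely many orbits of $L$-thick axes. Let $r>D_{L+3}$. We claim that
there are a vertex $v$ and a half-plane, containing the open ball of radius $r$
about $v$, whose arc at infinity lies in $\Lambda(v)$.

This will suffice. Indeed, the angle which such an arc subtends at $v$ tends to
$2\pi$ as $r\to\infty$. The visual measure of $\Lambda(v)$ from $v$ depends only
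on the orbit of $v$, so it takes finitely many values. It therefore equals $2\pi$
for some $v$, and then the closed set $\Lambda(v)$ is the whole circle.

To prove the claim, let $r'$ be given by Lemma~\ref{lem_edges}(iii) for $L+3$ and
$r$. We make a construction for each integer $K>r$, and then let $K\to\infty$.

\smallskip\noindent\textit{Two pinches.}
By Lemma~\ref{lem_pinch}, there are infinitely many $K$-pinches whose lines are
$L$-thick axes in different orbits. After translation, infinitely many of them
have the same vertex $z$. Their lines pass within $K$ of $z$, so a subsequence of
these oriented lines converges. By (H2), their terminal points are distinct.

Choose two lines $\gamma$ and $\gamma'$ far along this subsequence, and take
oriented upper half-plane coordinates in which $\gamma'$ is the upward imaginary
axis and $|z|=1$. Then $\gamma$ runs from a real number $\tau$ close to $0$ to a
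real number $\theta$ of large modulus. Exchanging the names of the two lines if
necessary, we may suppose that $\theta$ is positive. Thus we can arrange that
$$|\tau|\le1,\qquad \theta>4+\sinh r,\qquad
N(\gamma,z)\subseteq\{w:|w|\le2\},$$
and that $\gamma$ passes within distance $1$ of $\gamma'$. Note that
$N(\gamma',z)=\{w:|w|\le1\}$, and that the left side of $\gamma$ is the outside
of the semicircle on $[\tau,\theta]$. Let $\delta$ be the vertical line over
$\theta$, and put $U=\{w:\re w>\theta\}$. By (H4), the line $\delta$ is
$(L+3)$-thick.

\smallskip\noindent\textit{An outgoing path.}
The pinch $(\gamma',z)$ supplies paths from $z$ to vertices $y$ with
$\re y>\sinh K\cdot\im y$ and $|y|$ arbitrarily large. Since $K>r$, it follows
from \eqref{eq_sinh} that one of these paths ends in $U$ at distance greater than
$r$ from $\delta$. It starts outside $U$. Let $(u,v)$ be its first edge such that
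$v\in U$ and $d(v,\delta)>r$. Then $d(u,\delta)\le r$: if $u\in U$ this holds by
the choice of the edge, and otherwise it follows from Lemma~\ref{lem_edges}(ii).
By Lemma~\ref{lem_edges}(iii), we may replace $v$ by another successor of $u$ so
that
\begin{equation}\label{eq_v}
z\le v,\qquad v\in U,\qquad d(v,\delta)>r,\qquad d(u,v)\le r'.
\end{equation}

From $|\re u-\theta|\le\sinh r\cdot\im u$ we get $\theta\le(1+\sinh r)|u|$, and
hence $|u|>1$. So (P1) gives $d(u,\gamma')>K$. Therefore
$\sinh K\cdot\im u<|\re u|\le\theta+\sinh r\cdot\im u$, that is,
\begin{equation}\label{eq_ratio}
\theta/\im u>\sinh K-\sinh r.
\end{equation}

\smallskip\noindent\textit{An incoming path.}
The pinch $(\gamma,z)$ supplies a path to $z$ from a vertex $x$ on the left of
$\gamma$ with $|x-\theta|<\min\{1,\im u/K\}$. Let $\pi_K$ be the part of this path
from $x$ up to its first vertex in $N(\gamma,z)$. Every vertex of $\pi_K$ except
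the last is at distance greater than $K$ from $\gamma$. By
Lemma~\ref{lem_edges}(ii), all these vertices lie to the left of $\gamma$. Since
$z\le v$, every vertex of $\pi_K$ is an ancestor of $v$.

\smallskip\noindent\textit{The limit.}
Change coordinates by $w\mapsto(w-\theta)/\im u$, and let $\phi_K$ be the
resulting isometry from $\BH$ to the upper half-plane. It takes $U$ to the
quadrant $\re w>0$. The points $\phi_K(u)$, and hence by \eqref{eq_v} the points
$\phi_K(v)$, lie in a compact set independent of $K$. Translating by $\Gamma$ and
passing to a subsequence, we may therefore assume that $v$ does not depend on $K$
and that $\phi_K$ converges to an isometry $\phi$. The open ball of radius $r$
about $\phi(v)$ lies in the quadrant.

The line $\phi_K(\gamma)$ is the semicircle on $[(\tau-\theta)/\im u,\,0]$. By
\eqref{eq_ratio}, it converges to the imaginary axis, and its left side converges
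to the quadrant $\re w>0$. The first vertex of $\phi_K(\pi_K)$ tends to $0$. The
last has modulus at least $(\theta-2)/\im u$, and so tends to $\infty$. All
vertices but the last lie to the left of $\phi_K(\gamma)$, at distance greater
than $K$. Hence the paths $\pi_K$ escape, and any Hausdorff limit of their vertex
sets is carried by $\phi$ to a connected subset of $[0,\infty]$ containing $0$
and $\infty$. This subset must be all of $[0,\infty]$. So
$\phi\inv([0,\infty])\subseteq\Lambda(v)$, which proves the claim.
\end{proof}

Jacques and Short \cite{JacquesShort} proved that a finitely generated
semidiscrete semigroup of M\"obius transformations is a group if its backward
limit set is not a single point and lies in its forward limit set. We need an
analogue, in the case of a full limit set, which allows for several states and
infinitely many parabolic edges.

\begin{proposition}\label{prop_group}
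Suppose that the quotient graph $\Gamma\backslash Z$ is strongly connected and
that $\Lambda(v)=\partial\BH$ for some vertex $v$. Then there is a finite set $F$
such that every vertex $z$ satisfies $z\le f\le z$ for some $f\in F$.
\end{proposition}
\begin{proof}
Every vertex $z$ has an ancestor in the orbit of $v$, so
$\Lambda(z)=\partial\BH$. In particular, $\Anc(z)$ has vertices on both sides of
every line. It also spans a connected subgraph, if directions are ignored. Fix
$L$ as in the previous proof. By Lemma~\ref{lem_edges}(ii),
\begin{equation}\label{eq_meet}
d(\delta,\Anc(z))\le D_{L+3}\quad
\text{for all vertices $z$ and all $(L+3)$-thick lines $\delta$.}
\end{equation}
Put $K=D_{L+3}+4$. Suppose, for a contradiction, that for some $z_0$ there are
vertices arbitrarily far from $\Anc(z_0)$.

Let $\alpha$ be an $L$-thick axis. The vertices of $Z$ lie in a bounded
neighbourhood of $\Gamma\alpha$, so there are translates $\alpha_n$ of $\alpha$
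and points $m_n\in\alpha_n$ with $d(m_n,\Anc(z_0))\to\infty$. By \eqref{eq_meet},
some points of $\alpha_n$ are at distance at most $K$ from $\Anc(z_0)$. Let $p_n$
be one closest to $m_n$, and choose $z_n\le z_0$ with $d(p_n,z_n)\le K$. The
lengths of the segments $[p_n,m_n]$ tend to infinity. For large $n$, the segment
is at distance at least $K$ from $\Anc(z_0)$, and hence from $\Anc(z_n)$. Now
translate the $z_n$ into a fixed finite set of orbit representatives and pass to a
limit, using (H2). We obtain a representative $z$ and a ray, contained in a
translate of $\alpha$, which starts within $K$ of $z$ and is at distance at least
$K$ from $\Anc(z)$.

Infinitely many orbits of axes $\alpha$ yield the same $z$. Two of the
corresponding rays start within distance $1$ of each other, and by (H2) they have
different endpoints. By (H4), the line joining these endpoints is $(L+3)$-thick
and is at distance at least $K-3$ from $\Anc(z)$. This contradicts
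\eqref{eq_meet}.

Since there are finitely many orbits, it follows that there is a constant $M$
such that every vertex is within $M$ of every set $\Anc(z)$. Let $F$ be the set of
vertices within $M$ of some fixed vertex. Then every vertex has an ancestor in
$F$.

Call a vertex $z$ \textit{minimal} if $w\le z$ implies $z\le w$. Choose $f$
minimal in the finite preordered set $F$. If $w\le f$, then $f'\le w$ for some
$f'\in F$, and so $f\le f'\le w$. Thus $f$ is minimal in $Z$. Translates and
ancestors of minimal vertices are minimal, and by strong connectivity every
vertex is an ancestor of a translate of $f$. Hence $\le$ is symmetric, and the
result follows.
\end{proof}

\begin{theorem}\label{thm_bottleneck}
Let $\Gamma$ be a lattice, let $Z$ be a $\Gamma$-graph, and let $A$ and $B$ be
disjoint closed subsets of $\BH\cup\partial\BH$. Then there is a finite set $F$
of vertices such that, whenever $x\in A$ and $y\in B$ are vertices with $x\le y$,
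there is $z\in F$ with $x\le z\le y$.
\end{theorem}
\begin{proof}
Let $Z_1,\dots,Z_k$ be the preimages in $Z$ of the strongly connected components
of $\Gamma\backslash Z$. Each is a $\Gamma$-graph. By
Propositions~\ref{prop_limit} and~\ref{prop_group}, there is a finite set $F_0$
such that each vertex $z$ of each sweeping $Z_i$ satisfies $z\le f\le z$ for some
$f\in F_0$. Exhaust the vertices by finite sets
$F_0\subseteq F_1\subseteq\cdots$.

If no $F_n$ has the required property, choose for each $n$ a pair $x_n\le y_n$
for which it fails, and a path $\pi_n$ from $x_n$ to $y_n$. Then $\pi_n$ avoids
$F_n$, so these paths escape. By the choice of $F_0$, they also avoid every
sweeping $Z_i$. Now $\pi_n$ consists of at most $k$ subpaths, each in a single
$Z_i$, and at most $k-1$ further edges. The Euclidean distance between the ends of
each piece tends to zero. For the subpaths this is because the $Z_i$ concerned do
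not sweep, and for the edges it is Lemma~\ref{lem_edges}(i). This is impossible,
as $A$ and $B$ are at positive Euclidean distance.
\end{proof}

\section{A Local-to-Global Principle for Trees}\label{sec_local}

In this section we pass from the hyperbolic plane to the tree of a lattice. We
give three local conditions which ensure that reachability near a cusp line
cannot be increased by moving away from that line. We then use
Theorem~\ref{thm_bottleneck} to show that the least obvious of these conditions
can be met.

Let $\Gamma$ be a lattice with cusps, let $T$ be its tree, and let $Z$ be a set
with a map to the vertices of $T$. Distances and segments $[x,y]$ are now taken
in $T$. Fix an integer $R\ge2$. For a cusp line $\ell$, let $Z_\ell$ be the set
of elements at distance at most $R$ from $\ell$. Call a pair $(x,y)$
\textit{close} if $d(x,y)\le20R$. Suppose that we are given a relation $\tab$
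consisting of close pairs, and a preorder $\le_\ell$ on each $Z_\ell$. The
conditions are as follows.
\begin{itemize}
\item[(L1)] The relation $\tab$ is reflexive, and if $x\tab y\tab z$ and $(x,z)$
is close then $x\tab z$.
\item[(L2)] For a close pair $(x,y)$ in $Z_\ell$, we have $x\tab y$ if and only
if $x\le_\ell y$.
\item[(L3)] If $x\tab y$, the segment $[x,y]\cap\ell$ has at least two edges, and
$o$ is either end of this segment, then there is $z$ with $x\tab z\tab y$ and
$d(z,o)\le R$.
\end{itemize}
A pair $(x,y)$ is a \textit{short step} if $x\tab y$ and $d(x,y)\le10R$. It is a
\textit{long step along $\ell$} if $x\le_\ell y$ and $d(x,y)>10R$. Under (L2),
every pair with $x\le_\ell y$ is a step of one kind or the other. A
\textit{chain} is a finite sequence in which consecutive terms form steps.

The next proof pulls in a farthest point of a chain, as in the usual proof that
the Rips complex of a hyperbolic group is contractible \cite{BridsonHaefliger}.

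\begin{lemma}\label{lem_local}
Assume {\rm(L1)--(L3)}. If $\ell_0$ is a cusp line and there is a chain from
$x\in Z_{\ell_0}$ to $y\in Z_{\ell_0}$, then $x\le_{\ell_0}y$.
\end{lemma}
\begin{proof}
Fix $\ell_0$ and $x$, and write $|w|=d(x,w)$. Suppose that there is a chain
$x=x_0,\dots,x_m=y$ for which the conclusion fails. Choose one, allowing $y$ to
vary, so that $M=\max_i|x_i|$ is least and, subject to this, so that $M$ is
attained as few times as possible. If $M\le10R$, then all pairs of terms are
close, and (L1) and (L2) give $x\le_{\ell_0}y$. So $M>10R$.

Let $b=x_j$ be a term with $|b|=M$. For $0\le t\le M$, let $b_t$ be the vertex of
$[b,x]$ at distance $t$ from $b$. For a term $w$ of the chain, let $s(w)$ be the
length of $[b,w]\cap[b,x]$. If $s(w)\le t\le M$, then $b_t$ lies on $[w,x]$, and
so $d(w,b_t)=|w|-(M-t)\le t$. Hence any two terms satisfy
\begin{equation}\label{eq_s}
d(w,w')\le2\max\{s(w),s(w')\}.
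\end{equation}
If two elements lie in $Z_{\ell'}$, then $\ell'$ contains every point of the
segment between them which is at distance at least $R$ from both ends. It follows
that
\begin{itemize}
\item[$(*)$] if $w,w'\in Z_{\ell'}$ are terms with $s(w)\le2R$ and $s(w')\ge5R$,
then $\ell'$ contains $[b_{3R},b_{4R}]$.
\end{itemize}
Since $R\ge2$, at most one cusp line contains this segment.

Suppose that $j<m$ and that both steps at $b$ are short. The four-point
inequality for trees gives
$$d(x_{j-1},x_{j+1})+|b|\le
\max\{d(x_{j-1},b)+|x_{j+1}|,\ d(x_{j+1},b)+|x_{j-1}|\},$$
so $d(x_{j-1},x_{j+1})\le10R$. By (L1) we can delete $b$, contrary to minimality.

Therefore there are a cusp line $\ell$ and a term $a$ with $a,b\in Z_\ell$ and
$d(a,b)>10R$: either a step at $b$ is long, or $j=m$ and we take $a=x$. By
\eqref{eq_s} we have $s(a)>5R$, so $\ell$ contains $[b_R,b_{4R}]$. Thus the line
$\ell'$ in $(*)$ is always $\ell$.

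Let $x_i,\dots,x_k$ be the maximal run of consecutive terms which includes $x_j$
and on which $s\le2R$. Here $i\ge1$, since $s(x)=M$. The run has diameter at most
$4R$, so its steps are short, and $x_i\tab b\tab x_k$ by (L1). Put $w=x_{i-1}$, so
that $s(w)>2R$. We claim that there is $z\in Z_\ell$ with $z\le_\ell b$ such that
either $z=w$, or $(w,z)$ is a short step and $|z|<M$.

If the step $(w,x_i)$ is long, then $s(w)>5R$ by \eqref{eq_s}, so by $(*)$ it is
a step along $\ell$. Then $w\le_\ell x_i\le_\ell b$, and we take $z=w$.

Suppose instead that this step is short. Since $b_{2R}$ lies on $[w,x_i]$, we
have $d(w,b)\le12R$, and so $w\tab b$ by (L1). If $w\in Z_\ell$, we again take
$z=w$. If not, observe that $[w,b]\cap\ell$ contains $[b_R,b_{2R}]$, and let $o$
be its end nearer to $w$. By (L3) there is $z$ with $w\tab z\tab b$ and
$d(z,o)\le R$. Then $z\in Z_\ell$, and $z\le_\ell b$ by (L2). We have
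$$d(o,w)>R\qquad\text{and}\qquad d(o,b)\ge\min\{s(w),4R\}>R.$$
Since $o$ lies on $[x,w]$ or on $[x,b]$, it follows that $|o|<M-R$, and so
$|z|<M$. Moreover $s(w)\ge d(w,b)/2$ by \eqref{eq_s}, so
$$d(w,o)=d(w,b)-d(o,b)\le\max\{d(w,b)/2,\ d(w,b)-4R\}\le8R.$$
Thus $d(w,z)\le9R$, and the claim is proved.

If $k<m$, the same argument with directions reversed gives $z'\in Z_\ell$ with
$b\le_\ell z'$ such that either $z'=x_{k+1}$, or $(z',x_{k+1})$ is a short step
and $|z'|<M$. Since $z\le_\ell z'$, we may replace $x_i,\dots,x_k$ by $z,z'$,
omitting $z$ if it is $x_{i-1}$ and $z'$ if it is $x_{k+1}$. This removes $b$ and
adds no term at distance $M$ or more from $x$, contrary to minimality.

If $k=m$, then $(*)$ applied to $y$ and $x$ shows that $\ell_0=\ell$. Minimality,
applied to the chain which follows $x_0,\dots,x_{i-1}$ and ends at $z$, gives
$x\le_\ell z$. Hence $x\le_\ell z\le_\ell b\le_\ell y$, a final contradiction.
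\end{proof}

\begin{lemma}\label{lem_true}
Let $Z$ be a directed graph on which $\Gamma$ acts with finitely many orbits of
vertices, with an equivariant map from its vertices to those of $T$. Suppose
that, for some $R_0$, the ends of each edge are within $R_0$ of each other or of
a common cusp line. Then for all sufficiently large $R$, the restriction of $\le$
to close pairs satisfies {\rm(L3)}.
\end{lemma}
\begin{proof}
Place the vertices of $T$ equivariantly in the interiors of their polygons; this
is possible because the stabiliser of a polygon is finite. Each $\ell_\xi$ is then
within a uniformly bounded distance of the horoball at $\xi$, so $Z$ becomes a
$\Gamma$-graph.

Call a segment $e_1e_2e_3$ of $T$ an \textit{exit} if some cusp line $\ell_\xi$
contains $e_1$ and $e_2$ but not $e_3$, and call the common vertex of $e_2$ and
$e_3$ its \textit{corner}. Let $\sigma_1,\sigma_2,\sigma_3$ be the dual sides.
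Then $\sigma_1$ and $\sigma_2$ end at $\xi$, while $\sigma_3$ does not. Since
$\sigma_2$ separates $\sigma_1$ from $\sigma_3$, a common endpoint of $\sigma_1$
and $\sigma_3$ would be a second common endpoint of $\sigma_1$ and $\sigma_2$,
which is impossible. So the half-planes cut off by $\sigma_1$ and $\sigma_3$, on
the sides away from $\sigma_2$, have disjoint closures in the closed disc.

Apply Theorem~\ref{thm_bottleneck} to these closures, in both orders. There are
finitely many orbits of exits, so we obtain $R_1$ with the following property. If
$x\le y$ and $[x,y]$ traverses an exit in either direction, then some $z$ with
$x\le z\le y$ is within $R_1$ of its corner.

Now let $R\ge R_1$, and let $x$, $y$ and $o$ be as in (L3). If $x$ or $y$ is
within $R$ of $o$, take it as $z$. Otherwise $o$ is the corner of an exit
contained in $[x,y]$, and we obtain $z$ with $x\le z\le y$ and $d(z,o)\le R$.
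Then $d(x,z)\le d(x,o)+R<d(x,y)$, and similarly $d(z,y)<d(x,y)$. So both pairs
are close.
\end{proof}

\section{Graphs of Groups, Surface Groups and Hyperbolic Towers}\label{sec_gog}

In this section we prove the main theorem and draw some consequences. Membership
in a rational subset is witnessed by a path, so the task is to find a finite
witness for non-membership. Ours is a finite table of shortcuts which is
saturated, in the spirit of \cite{Benois69} and \cite{KSS}. Long journeys along
an edge group are not recorded in the table. They are left to the algorithm for
the neighbouring vertex group.

\begin{theorem}\label{thm_main}
Let $G$ be the fundamental group of a finite, connected, non-empty graph of
finitely generated groups. Suppose that every edge either has finite edge group
or has a hanging endpoint. Then $G$ has decidable rational subset problem if and
only if every vertex group has decidable rational subset problem.
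\end{theorem}
\begin{proof}
The vertex groups are finitely generated subgroups of $G$, so the condition is
necessary. We assume that it holds, and describe an algorithm for $G$.

\smallskip\noindent\textit{Preparing the splitting.}
Delete the edges with finite group. Then $G$ is the fundamental group of a graph
of groups with finite edge groups, whose vertex groups are the fundamental groups
of the remaining components. By Theorem~\ref{thm_kss}, we may therefore assume
that all edge groups are infinite and that there is at least one edge.

Fix a suitable lattice structure at each hanging vertex, and call the other
vertices \textit{ordinary}. Subdivide each edge with two hanging endpoints by a
new ordinary vertex carrying the edge group. For each orbit of cusps at a hanging
vertex which belongs to no edge, attach a new edge leading to a new ordinary
vertex, both carrying the stabiliser of a cusp in that orbit. These changes do
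not affect $G$. The new vertex groups are virtually cyclic, so they have
decidable rational subset problem \cite[Corollary~3.5]{KSS}.

Let $\CT$ be the Bass--Serre tree, and write $G_u$ for the stabiliser of a vertex
$u$. Every edge of $\CT$ now joins a hanging vertex to an ordinary one. For each
hanging vertex $v$ of $\CT$, take a copy $T_v$ of the tree of the lattice $G_v$.
Inducing from orbit representatives, we make $G$ act on the disjoint union of
these trees, which we call the \textit{forest}, so that $gT_v=T_{gv}$. The
definition of a hanging vertex gives an equivariant bijection $w\mapsto\ell(v,w)$
from the neighbours of $v$ in $\CT$ to the cusp lines of $T_v$.

All these objects are computable. Indeed, each vertex group has decidable word
problem, and decidable membership in its edge groups, since these are rational
subsets. By the normal form theorem \cite{Serre}, we can therefore solve the word
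problem in $G$ and compute its action on $\CT$. In particular, we can recognise
the elements of a vertex stabiliser and rewrite them in its generators. The
action on the forest has finite stabilisers and finitely many orbits of vertices
and edges, so it is specified by a fixed finite amount of data.

\smallskip\noindent\textit{Preparing the automaton.}
We are given an automaton over the generators of $G$ and states $p_0$ and $q_0$,
and must decide whether $(1,p_0)\le(1,q_0)$.

Fix a set of orbit representatives for the vertices of the forest, and let $t_*$
be one of them. For each generator $a$, fix a sequence $g_0t_0,\dots,g_nt_n$ of
vertices of the forest, where $n\ge1$, the $t_i$ are representatives,
$t_0=t_n=t_*$, $g_0=1$ and $g_n=a$. Since $\CT$ is connected, we can do this so
that consecutive terms lie in trees $T_v$ and $T_{v'}$ with $v$ and $v'$ equal or
at distance two. Replace each edge of the automaton labelled $a$ by a path with
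labels $g_{i-1}\inv g_i$. Put $t(q)=t_*$ for the old states $q$, and $t(q)=t_i$
for the $i$th new state on such a path.

Let $Z$ be the configuration graph of the new automaton, and map $(g,q)$ to the
vertex $g\,t(q)$ of the forest. There is a constant $R_0\ge2$, independent of the
automaton, such that each edge of $Z$ is of one of two kinds.
\begin{itemize}
\item Its ends lie in the same tree, at distance at most $R_0$. We call such an
edge \textit{internal}.
\item Its ends lie in different trees $T_v$ and $T_{v'}$, within $R_0$ of
$\ell(v,w)$ and $\ell(v',w)$ respectively, where $w$ is the common neighbour of
$v$ and $v'$. We say that such an edge \textit{crosses} $w$.
\end{itemize}

\smallskip\noindent\textit{Tables.}
Let $R\ge R_0$. For a hanging vertex $v$, let $Z_v$ be the set of configurations
lying in $T_v$. We use the notation of Section~\ref{sec_local} in each of these
sets. For an ordinary vertex $w$, let $Z_w$ be the union of the sets
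$Z_{\ell(v,w)}$ over the neighbours $v$ of $w$. Thus $Z_v\cap Z_w=Z_{\ell(v,w)}$
whenever $v$ and $w$ are adjacent.

A \textit{table of radius $R$} is a $G$-invariant relation $\tab$ on
configurations, consisting of close pairs which each lie in a single tree. There
are finitely many orbits of such pairs, so a table is a finite object. Given a
table, let $\le_w$ be the preorder on $Z_w$ generated by the edges which cross $w$
and the pairs $x\tab y$ with $x,y\in Z_w$. Let $\le_{\ell(v,w)}$ be its restriction
to $Z_{\ell(v,w)}$. Call the table \textit{valid} if it contains all internal
edges and (L1)--(L3) hold in every $Z_v$.

The group $G_w$ acts freely on $Z_w$. It has finitely many orbits, because it has
finitely many orbits of neighbours $v$, and $G_v\cap G_w$ has finitely many
orbits on $\ell(v,w)$. Each configuration belongs to only finitely many of the
pairs which generate $\le_w$. On choosing orbit representatives, we can therefore
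identify these pairs with the edges of the configuration graph of a finite
automaton over $G_w$, and we can compute this automaton. So whether $x\le_w y$ is
an instance of the rational subset problem for $G_w$, and is decidable. Up to the
action of $G$, the definition of validity concerns only finitely many tuples of
configurations and cusp lines. Hence we can decide whether a table is valid.

\smallskip\noindent\textit{Claim 1. If a table is valid, $w$ is ordinary, and
$x,y\in Z_w$ satisfy $x\le y$, then $x\le_w y$.}

For a hanging vertex $v$, write $x\le_v y$ if there is a chain from $x$ to $y$ in
$Z_v$. By Lemma~\ref{lem_local}, the preorders belonging to two adjacent vertices
of $\CT$ agree on the intersection of their domains. Internal edges are short
steps. So a path from $x$ to $y$ gives relations
$$x=x_0\le_{u_1}x_1\le_{u_2}\cdots\le_{u_m}x_m=y$$
for some vertices $u_i$ of $\CT$. By inserting trivial relations and merging
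consecutive relations at the same vertex, we can arrange that $u_1,\dots,u_m$ is
a walk in $\CT$ from $w$ to $w$. Take such an expression with $m$ least. If $m>1$,
the walk backtracks, so $u_{i-1}=u_{i+1}$ for some $i$. Then $x_{i-1}$ and $x_i$
lie in $Z_{u_i}\cap Z_{u_{i-1}}$, so $x_{i-1}\le_{u_{i-1}}x_i$. Three consecutive
relations now merge into one, which is a contradiction. Hence $m=1$, as required.

\smallskip\noindent\textit{Claim 2. For large $R$, the restriction of $\le$ to
close pairs is a valid table, and for this table $x\le_w y$ implies $x\le y$.}

The last assertion is clear, and (L2) follows from it and the definition of
$\le_w$. It is also clear that the table contains the internal edges and satisfies
(L1).

For (L3), fix a hanging vertex $v$. Make $Z_v$ into a directed graph whose edges
are all the pairs $x\le y$ which are within $R_0$ of each other or of a common
cusp line. Since $\CT$ is a tree, a path in $Z$ which leaves $Z_v$ by an edge
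crossing $w$ can next enter $Z_v$ only by an edge crossing $w$. Both ends of such
an excursion are within $R_0$ of $\ell(v,w)$. So reachability in the new graph is
exactly the restriction of $\le$ to $Z_v$. Lemma~\ref{lem_true}, applied to the
lattice $G_v$, gives (L3) in $Z_v$ for all large $R$. There are finitely many
orbits of hanging vertices, so the claim follows.

\smallskip\noindent\textit{The algorithm.}
The vertex $t_*$ lies on some cusp line $\ell(v_0,w_0)$. So the configurations
$x=(1,p_0)$ and $y=(1,q_0)$ lie in $Z_{w_0}$, whatever the radius. Run two
searches in parallel. The first looks for a path from $x$ to $y$ in $Z$. The second
looks for a valid table, of any radius, for which $x\le_{w_0}y$ fails. If $x\le y$,
then the first search succeeds, and by Claim~1 the second does not. Otherwise the
first does not succeed, and by Claim~2 the second does.
\end{proof}

The theorem of \cite{KSS} is the case in which there are no infinite edge groups.
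The simplest new case is that of a single surface attached to an arbitrary group.

\begin{corollary}\label{cor_glue}
Let $S$ be a compact connected surface of negative Euler characteristic, whose
boundary components are represented by $c_1,\dots,c_n\in\pi_1(S)$, with $n\ge1$.
Let $H$ be a finitely generated group, and let $h_1,\dots,h_n\in H$ have infinite
order. Then
$$\langle\,H,\ \pi_1(S),\ t_2,\dots,t_n\mid c_1=h_1,\
t_ic_it_i\inv=h_i\ \ (2\le i\le n)\,\rangle$$
has decidable rational subset problem if and only if $H$ does. In particular, this
holds for the amalgamated product $\langle H,a,b\mid[a,b]=h\rangle$, for any
$h\in H$ of infinite order.
\end{corollary}

Taking $H$ to be free settles the question about surface groups discussed in
\cite{FoniqiGray,FGN}.

\begin{corollary}\label{cor_surface}
The rational subset problem, and hence the submonoid membership problem, is
decidable for the fundamental group of every compact surface and for every
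finitely generated Fuchsian group.
\end{corollary}
\begin{proof}
The fundamental group of a closed orientable surface of genus at least two has
the form $\langle H,a,b\mid[a,b]=h\rangle$ with $H$ free and $h\ne1$. So
Corollary~\ref{cor_glue} and Benois' theorem \cite{Benois69} apply to it. Every
other group in the statement has a subgroup of finite index which is free, abelian
or of this form. Decidability passes to finite extensions by \cite{Grunschlag99};
see also \cite[Corollary~3.4]{KSS}.
\end{proof}

Theorem~\ref{thm_main} applies equally to any number of surfaces of negative Euler
characteristic whose boundary components are glued to common circles. It can also
be iterated, as in the following application.

\begin{corollary}\label{cor_tower}
Every finitely generated group which is elementarily equivalent to a non-abelian
free group has decidable rational subset problem.
\end{corollary}
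\begin{proof}
By a theorem of Sela \cite{Sela06}, in the form given in \cite[Theorem~3.6]{LPS},
such a group is an extended hyperbolic tower over the trivial group. In particular,
it is reached from the trivial group by finitely many operations of two kinds. The
first is to take a free product with finitely generated free groups and closed
surface groups. The second is to pass to the fundamental group of a finite graph
of groups of the following form. Each vertex carries either a free factor of the
previous group or a compact surface of negative Euler characteristic. Each edge
joins a vertex of one kind to a vertex of the other, and the edge groups at a
surface vertex are those of its boundary components, each used once. Operations of
the first kind preserve decidability by Corollary~\ref{cor_surface} and
Theorem~\ref{thm_kss}, and those of the second kind do so by
Theorem~\ref{thm_main}.
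\end{proof}

\section{Geodesic Languages and Boolean Operations}\label{sec_benois}

Benois \cite{Benois69} showed that the reduced words representing a rational
subset of a free group form a regular language. In this section we prove the
corresponding statement for cocompact lattices, and so in particular for closed
hyperbolic surface groups.

Let $G$ be a cocompact lattice with a finite symmetric generating set, and write
$|g|$ for word length. For $X\subseteq G$, let $\Geo(X)$ be the set of all geodesic
words which represent elements of $X$. Since $G$ is hyperbolic, $\Geo(G)$ is regular
and is the language of an automatic structure \cite[Theorem~3.4.5]{Epstein92}.

\begin{lemma}\label{lem_word}
For each finite automaton over $G$ there is an integer $R$ with the following
property. If $(g,p)\le(h,q)$ and $m\in G$ lies on a geodesic from $g$ to $h$ in
the Cayley graph, then $(g,p)\le(mk,r)\le(h,q)$ for some state $r$ and some $k\in G$
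with $|k|\le R$.
\end{lemma}
\begin{proof}
Fix $o\in\BH$. The map $(g,p)\mapsto go$ makes the configuration graph a
$G$-graph. By translation we need only consider $m=1$. If the lemma fails, take a
counterexample $(g_n,p_n)\le(h_n,q_n)$ for each $R=n$. Then $|g_n|>n$ and $|h_n|>n$.
By the stability of quasi-geodesics \cite{BridsonHaefliger}, the hyperbolic
segments $[g_no,h_no]$ all meet some compact set. So along a subsequence, $g_no$ and
$h_no$ converge to distinct boundary points. Theorem~\ref{thm_bottleneck}, applied
to disjoint closed neighbourhoods of these points, gives a contradiction.
\end{proof}

The passage from this lemma to regularity is like the one used by Gersten and
Short \cite{GerstenShort} for quasiconvex subgroups. Effectiveness needs a further
argument, because we have no bound on $R$.

\begin{theorem}\label{thm_benois}
Let $G$ be a cocompact lattice. For every rational subset $X$ of $G$, the language
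$\Geo(X)$ is regular. Moreover, there is an algorithm which, given an automaton for
$X$, produces an automaton for $\Geo(X)$.
\end{theorem}
\begin{proof}
Take an automaton for $X$ with initial state $i$, and let $X_{pq}\subseteq G$ be
the set of labels of paths from $p$ to $q$. It suffices to treat the sets $X_{iq}$.
Let $R$ be as in Lemma~\ref{lem_word}.

A geodesic word $uv$ represents an element of $X_{iq}$ exactly if there are a state
$r$ and an element $k$ with $|k|\le R$ such that $uk\in X_{ir}$ and
$k\inv v\in X_{rq}$. Hence the set of words $v$ with $uv\in\Geo(X_{iq})$ is
determined by the two sets
$$\{v:uv\in\Geo(G)\}\qquad\text{and}\qquad\{(k,r):|k|\le R,\ uk\in X_{ir}\}.$$
Each of these takes finitely many values as $u$ varies. By the Myhill--Nerode
theorem, $\Geo(X_{iq})$ is regular.

To find these languages, enumerate all pairs consisting of a positive integer $n$
and a family of regular languages $L_q\subseteq\Geo(G)$, one for each state. Let
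$S_q$ be the image of $L_q$ in $G$, and let $W_{pq}$ be the finite set of labels of
paths from $p$ to $q$ with at most $n$ edges. Test whether
\begin{itemize}
\item[(i)] $L_q=\Geo(S_q)$ for every $q$;
\item[(ii)] $1\in S_i$, and $S_pa\subseteq S_q$ for every edge from $p$ to $q$
labelled $a$; and
\item[(iii)] every $g\in S_q$ either lies in $W_{iq}$, or has the form $hk$ with
$h\in S_p$, $k\in W_{pq}$ and $|h|<|g|$, for some state $p$.
\end{itemize}
These are first-order statements about the languages $L_q$ and $\Geo(G)$, the
comparison of lengths, and the relations ``$uk=v$ in $G$'' on geodesic words for
finitely many $k$. These relations are recognised by computable synchronous
automata, so the statements are decidable \cite[Sections~1.4 and~2.3]{Epstein92}.

Condition (ii) implies that $X_{iq}\subseteq S_q$, and (iii) gives the reverse
inclusion by induction on $|g|$. So any family which passes the test is the one we
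want. Conversely, the family $L_q=\Geo(X_{iq})$ satisfies (i) and (ii). Take $n$ so
large that each $W_{pq}$ contains all elements of $X_{pq}$ of length at most $2R+1$.
If $g\in X_{iq}$ and $|g|>R$, apply Lemma~\ref{lem_word} to a point $m$ at distance
$R+1$ from $g$ on a geodesic from $1$ to $g$. This gives $g=hk$ with $h\in X_{ip}$,
$k\in X_{pq}$, $|h|<|g|$ and $|k|\le2R+1$. Thus (iii) holds, and the search
terminates.
\end{proof}

\begin{corollary}\label{cor_boolean}
The rational subsets of a cocompact lattice are effectively closed under
intersection and complement. Inclusion and equality of rational subsets are
decidable.
\end{corollary}
\begin{proof}
We have $\Geo(X\cap Y)=\Geo(X)\cap\Geo(Y)$ and
$\Geo(G\setminus X)=\Geo(G)\setminus\Geo(X)$. Also $X\subseteq Y$ exactly if
$\Geo(X)\subseteq\Geo(Y)$. So the statements follow from
Theorem~\ref{thm_benois} and the corresponding facts about regular languages.
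\end{proof}

\section{Other Cyclic Splittings}\label{sec_questions}

In this section we consider how far the hypotheses of Theorem~\ref{thm_main} might
be relaxed. Let
$$H=\langle a,b,c\mid[a,b]=[b,c]=1\rangle\cong F_2\times\BZ,$$
which has decidable rational subset problem \cite[Theorem~6.5]{KSS}. The
amalgamated product $P=H*_{\langle c\rangle}\langle c,d\mid[c,d]=1\rangle$ is the
graph group on a three-edge line, which does not \cite{LohreySteinberg}. We can view
$P$ as obtained by joining its two factors with an annulus. So the assumption of
negative Euler characteristic is needed.

Both conditions in the definition of a hanging vertex are needed as well. Let $z$
generate the boundary subgroup of a one-holed torus. If we attach both factors of $P$
to this one boundary component, by $c=z$, then the resulting group contains $P$.
Suppose instead that we attach only $H$, by $c=z^2$, so that the edge group has
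index two in the cusp stabiliser. The resulting group contains
$H*_{\langle c\rangle}zHz\inv$, in which $H$ and $zbz\inv$ generate a copy of $P$.

These examples all contain $F_2\times\BZ$. It remains possible that a free vertex
group with any malnormal family of cyclic edge groups behaves like a hanging
vertex. Our proof does not show this, since Propositions~\ref{prop_limit}
and~\ref{prop_group} depend on the fact that a line separates the plane.

\begin{question}
Is the rational subset problem decidable for
\begin{itemize}
\item[(i)] every hyperbolic group which is the fundamental group of a finite graph
of free groups with cyclic edge groups?
\item[(ii)] every limit group?
\item[(iii)] the direct product of a closed hyperbolic surface group with $\BZ$?
\end{itemize}
\end{question}

Finally, Theorem~\ref{thm_bottleneck} is proved by compactness, and we obtain no
explicit bound on the running time of our algorithms.

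\begin{question}
For a fixed closed hyperbolic surface group, how fast can the least constant $R$ in
Lemma~\ref{lem_word} grow with the size of the automaton? Is the rational subset
problem decidable in polynomial time?
\end{question}

\end{document}
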